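# Pinned distances in the plane, up to a power of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every point of an $n$-point planar set determines at least $n/(\log n)^{O(1)}$ distinct distances. This settles Erdős's pinned distance conjecture up to the exponent of the logarithm. The best previous bound was $n^{1-o(1)}$, with no rate. The result follows from a polylogarithmic bound on a fractional moment of the point–bisector incidence count.

## 1. Introduction

Let $P$ be a set of $n$ points in the plane. For distinct $x,y\in P$ put
$$k(x,y)=\#\{y'\in P:|x-y'|=|x-y|\},$$
and let $\Delta(x)$ be the number of distinct nonzero distances from $x$ to points of $P$. Erdős conjectured that $\max_x\Delta(x)\gg n/\sqrt{\log n}$, which would be sharp for the square grid.

The number $k(x,y)-1$ counts the points $y'$ for which the perpendicular bisector of $yy'$ passes through $x$. Lund, Sheffer and de Zeeuw [LSZ] introduced bisector energy and applied it to these incidences. Lund and Petridis [LP] developed the connection with pinned distances.

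**Previous results.** Guth and Katz [GK] proved that $P$ determines $\gg n/\log n$ distances in total, but their method does not give many distances from one point. For $\max_x\Delta(x)$, Solymosi and Tóth [ST] obtained $\gg n^{6/7}$, and Katz and Tardos [KT] obtained $\gg n^{0.8641}$.

In September 2026, OpenAI [O] proved that for each fixed $s>0$ only $o(n^2)$ pairs have $k(x,y)\ge n^s$. Hence, for fixed $\varepsilon$, all but $o(n)$ points have $\Delta(x)\ge n^{1-\varepsilon}$. That theorem gives no rate.

**Theorem 1.** There are absolute constants $c,C_0>0$ such that every set of $n\ge3$ points in the plane satisfies
$$\sum_{x\ne y}k(x,y)^c\le n^2(\log n)^{C_0}.$$

Hölder's inequality gives $\sum_yk(x,y)^c\ge(n-1)^{1+c}\Delta(x)^{-c}$, so we obtain the following.

**Corollary 2.** For every $t\ge1$, at most $t^{-c}n^2(\log n)^{C_0}$ pairs have $k(x,y)\ge t$, and $O(t^{-c}n(\log n)^{C_0})$ points have $\Delta(x)\le n/t$. In particular, all but $O(n/\log n)$ points satisfy
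$$\Delta(x)\ge \frac{n}{(\log n)^{(C_0+1)/c}},$$
and at most $n^{1-c\varepsilon+o(1)}$ points have $\Delta(x)\le n^{1-\varepsilon}$.

The grid shows that some power of $\log n$ is necessary. We do not compute the constants, and we do not obtain the conjectured exponent $1/2$.

**Method and credit.** We build on [O]. From it we take the passage to an extremal configuration in a number field, the reading of the product formula as an identity about cells, and the resulting variance bound (Lemma 5). Lemmas 7 and 9 have counterparts there for graphs of positive density. All of these are proved here in the form we need.

The new difficulty is that our circles may contain only polylogarithmically many points. The variance bound then says nothing about them at most scales. We proceed as follows.

- A weighted extremal problem makes a counterexample regular (§3).
- In such a counterexample, the sides of many isosceles triangles have a large common divisor (§§6–8).
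- An interpolation determinant, in the spirit of [BP] and [SUZ], turns this divisor into an algebraic relation (§8).
- The relation forces many triangles to use only $n^{o(1)}$ apex angles (§9).
- An extremal counterexample cannot have so few angles (§5).

We argue along a sequence of counterexamples. All $o(\cdot)$ terms refer to this sequence, and inequalities are asserted for its late terms. Implied constants are absolute unless stated otherwise.

## 2. Quoted results

We identify the plane with $\mathbb C$ and write $h$ for the absolute logarithmic Weil height.

**(Z)** [Z] If $\zeta\notin\{0,1,e^{\pm\pi i/3}\}$ is algebraic, then $h(\zeta)+h(1-\zeta)\ge0.24$.

**(E)** Elekes's theorem on rich lines, in the form of [PRRW, Theorem 2.3], which holds over $\mathbb C$ as noted there. Suppose each of $k$ invertible affine maps of $\mathbb C$ sends at least $\delta n$ points of an $n$-set into that set, where $\delta\gg n^{-1/2}$. Then either $\gg\delta^{12}k^3/n^2$ of the maps have the same multiplier, or $\gg\delta^6k^2/n$ of them agree at some point.

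**(A)** If $T\subset\mathbb R$ has size at most $n$ and additive energy $n^{3-o(1)}$, then it has a subset of size $n^{1-o(1)}$ whose sumset has size at most $n^{1+o(1)}$ (Balog–Szemerédi–Gowers; see [TV]). If $\phi$ is strictly convex or concave, then $|T+T|\,|\phi(T)+\phi(T)|\gg|T|^{5/2}$ [ENR].

**(S)** [PZ, Lemma 2.5] An irreducible real plane curve of degree $d$, other than a line or circle, has at most $4d$ symmetries.

**(R)** [RSZ, Theorem 1.1, the remark after it, and Theorem 6.1] Let $F$ be an irreducible complex polynomial of degree $d$ that depends on each of its three variables. Either $F$ has $O(d^{13/2}n^{11/6})$ zeros on every product of three $n$-sets, or for every $M$ it has at least $M^2/4$ zeros on some product of three $M$-sets. Also, $M$-sets on three fixed irreducible plane curves span $O(M^{11/6})$ collinear triples of distinct points, unless the union of the curves is a line or a cubic. The last constant depends on the degrees.

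We need the last statement for growing degrees. Call a triple in $\Gamma_1\times\Gamma_2\times\Gamma_3$ *proper* if its points are distinct and lie on a line other than the $\Gamma_i$.

**Lemma 3.** Suppose that sets of at most $n$ points on irreducible curves $\Gamma_1,\Gamma_2,\Gamma_3$ of degree $n^{o(1)}$ span $n^{2-o(1)}$ proper triples. Then $\Gamma_1\cup\Gamma_2\cup\Gamma_3$ has degree at most $3$.

*Proof.* Two entries of a proper triple determine the third up to finitely many choices. Collinearity therefore defines a surface of degree $n^{o(1)}$ in $\Gamma_1\times\Gamma_2\times\Gamma_3$. Some component $V$ contains $n^{2-o(1)}$ of our triples, and proper triples are Zariski open in $V$.

Apply a generic linear functional to each entry. The image of $V$ is an irreducible surface $F=0$ of degree $n^{o(1)}$, and $F$ depends on all three variables. By (R), for every $M$ it has $M^2/4$ zeros on a product of $M$-sets. All but $O_V(M)$ of these lift to proper triples, on sets of size $O_V(M)$. Let $M\to\infty$ and apply the second part of (R). ∎

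## 3. Extremal weights

A *system* consists of disjoint finite sets $X,Y$ of algebraic numbers and a family of *classes* $(x,C)$. Here $x\in X$, the set $C\subset Y$ lies on a circle centred at $x$, and classes with the same $x$ are disjoint.

A *weight* is a function $f\ge0$ on $X\cup Y$ whose support $P$ has size $n\ge2$. For $0<\gamma\le1/4$ put
$$g=\min(f^{1/2},f^{3/2}),\qquad \mathcal N=\sum_{(x,C)}g(x)g(C)^{1+\gamma},\qquad \mathcal Z=\sum_{p\ne p'}f(p)f(p'),\qquad\Phi=\mathcal N/\mathcal Z,$$
where $g(C)=\sum_{y\in C}g(y)$.

Both $g$ and $g^{1+\gamma}$ are at most $f\phi$, where $\phi=\min(f,1/f)^{1/4}$. By Hölder's inequality,
$$\mathcal N\le n^\gamma\sum_{x\in X,\,y\in Y} f(x)f(y)\phi(x)\phi(y).$$
Thus $\Phi\le n^\gamma$. Moreover, along weights that converge in $[0,\infty]^{X\cup Y}$, we have $\Phi\to0$ unless all limits are finite and at least two are positive. So $\Phi/(\log_2n)^B$ attains its maximum for each $B\ge1$.

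An *extremal sequence* is a sequence of systems, with parameters $\gamma\to0$ and $B\ge1$, and weights maximizing $\Phi/(\log_2n)^B$, such that $\Phi\to\infty$. Then $n^\gamma\to\infty$. Sections 3–9 concern such a sequence.

Choose a class $(x,C)$ with probability $g(x)g(C)^{1+\gamma}/\mathcal N$. Then choose $y,y'$ independently from $\nu_C=g|_C/g(C)$. The *angle* is
$$u=(y'-x)/(y-x),\qquad |u|=1.$$
Let $\mu$ be the average of the laws of $x$ and $y$. These laws are $2\mu|_X$ and $2\mu|_Y$. Call a probability measure *spread* if its atoms are at most $n^{-1/2}$.

**Lemma 4.**

(a) $\mu(p)\asymp f(p)/f(P)=n^{-1+O(\gamma)}$ for all $p\in P$. Each pair $(x,y)$ has probability at most $n^{-2+o(1)}$.

(b) $\Pr(y=y',\ p\in\{x,y\})=o(\mu(p))$, uniformly in $p$.

(c) A set of triples $(x,y,y')$ with $y\ne y'$, in which each pair $(y,y')$ occurs at most $60$ times, has probability $o(1)$.

(d) Fix $j$, and let $y_1,\dots,y_j$ be independent copies of $y$ given $x$. The law of $x$ given $y_1,\dots,y_j$ is spread with probability $1-o(1)$. This holds uniformly conditional on $y_1$.

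*Proof.* (a) Vary $\log f(p)$ in both directions. The one-sided derivatives of $\log g(p)$ lie in $[1/2,3/2]$, and $\partial\log\mathcal N/\partial\log g(p)\asymp\mu(p)$. Maximality therefore gives
$$\mu(p)\asymp f(p)f(P\setminus p)/\mathcal Z.$$
With $f^*=\max f$, we also have $\mu(p)\mathcal N\le g(p)f(P\setminus p)(nf^*)^\gamma$. Since $\Phi\to\infty$, it follows that $\max(f(p),1/f(p))\le(nf^*)^{2\gamma}$. Hence $f^*\le n^{4\gamma}$ and $f(p)=n^{O(\gamma)}$, which gives (a).

(b) The triple $(x,y,y)$ has probability at most $g(x)g(y)^{1+\gamma}/\mathcal N\le f(x)f(y)/(\Phi\mathcal Z)$.

(c) If $g(C)^\gamma\le\max(1,g(x))$, then $g(x)g(C)^\gamma\le f(x)$. These classes have total probability at most $1/\Phi$. In any other class $g(x)g(C)^{\gamma-1}\le1$, so a triple has probability at most $f(y)f(y')/(\Phi\mathcal Z)$.

(d) Each tuple $(x,y_1,\dots,y_j)$ has probability at most $n^{-j-1+o(1)}$. So each failing $(y_1,\dots,y_j)$ has probability at most $n^{-j-1/2+o(1)}$. Sum over $y_2,\dots,y_j$. ∎

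## 4. Cells

Let $\mathbb K\subset\mathbb C$ be a Galois number field containing $P$ and $i$. For each place $v$, let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$. **All sums over $v$ carry the weights $[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$.** Thus, for $z\ne0$,
$$\sum_v\log|z|_v=0,\qquad h(z)=\sum_v\log^+|z|_v.$$
Put $\chi_v=1$ at archimedean places and $\chi_v=0$ elsewhere, so that $\sum_v\chi_v=1$.

Define $\bar v$ by $|z|_{\bar v}=|\bar z|_v$. Then $|x-y|_v|x-y|_{\bar v}$ is constant on each class.

We put a measure $m_v$ on closed balls. At a finite place, count the balls of each radius $r>0$ and integrate against $dr/r$. At an archimedean place, use discs in $\mathbb K_v=\mathbb C$, with measure $d(\text{centre})\,dr/(\pi r^3)$. Direct integration gives three facts, which we use freely.

- The balls with radius in $[r,r']$ that contain a given point have measure $\log(r'/r)$.
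- The balls with radius in $[r,r']$ that contain a given ball of radius $r$ have measure $\log(r'/r)-O(\chi_v)$.
- The balls of radius at least $r$ that meet, but do not contain, a given ball of radius $r$ have measure $O(\chi_v)$.

A *cell* is a ball $Q$ containing at least two points of $P$, but not all of them. Restrict $m_v$ to cells and let $m=\sum_vm_v$. This is a finite measure, and $\int$ will mean integration against it. Write
$$|Q|=|Q\cap P|,\qquad\theta=\mu(Q),\qquad q=\nu_C(Q).$$

By scaling, there are constants $c_v$ such that, for distinct $p,p'\in P$,
$$m_v\{Q\ni p,p'\}=c_v-\log|p-p'|_v.\tag{1}$$
By the product formula,
$$m\{Q\ni p,p'\}\ \text{ is the same for all pairs }p\ne p'.\tag{2}$$
The three facts above also give
$$m\{Q: p,p'\in Q,\ p''\notin Q\}=h\Big(\frac{p''-p}{p'-p}\Big)+O(1).\tag{3}$$

For a probability measure $\nu$ on $P$, let $\nu^{[2]}(Q)$ be the probability that two samples from $\nu$ lie in $Q$, given that they are distinct. If the atoms of $\nu$ are at most $\kappa\le1/2$, expanding the definition gives
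$$|\nu^{[2]}(Q)-\nu(Q)^2|\le4\kappa\,\nu(Q)(1-\nu(Q)).\tag{4}$$

Define
$$W=1+\int\mu^{[2]}(1-\theta),\qquad L(t)=\int_{\theta<t}\mu^{[2]},\qquad H=1+\mathbb E\,h(u).$$
For $t\ge n^{-1/2}$ we have $\int_{\theta\ge t}\theta(1-\theta)\ll W/t$.

Now compare the maximizer $f$ with its restriction to a cell. This gives
$$\mathbb E\,[1_{x\in Q}\,q^{1+\gamma}]\le\frac{\mathcal Z(f1_Q)}{\mathcal Z(f)}\Big(\frac{\log|Q|}{\log n}\Big)^B.$$
By (2), $\mathbb E[1_{x\in Q}q]$ and $\mathcal Z(f1_Q)/\mathcal Z(f)$ have the same integral. The latter is $\asymp\mu^{[2]}(Q)$ by Lemma 4(a). Hence
$$\int\mu^{[2]}\Big(1-\Big(\frac{\log|Q|}{\log n}\Big)^B\Big)\ll J:=\int\mathbb E\,[1_{x\in Q}\,q(1-q^\gamma)].\tag{5}$$
By (3),
$$J\le\int\mathbb E\,[1_{x\in Q}\,q(1-q)]\ll H.\tag{6}$$

**Lemma 5.** Let $n^{-1/2}\le\kappa\le t/2\le1/4$. Let $\nu$ be a random probability measure on $P$, and let $\mathcal B$ be an event on which its atoms are at most $\kappa$. If $\mathbb E[1_{\mathcal B}\nu]\le b\mu$, then
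$$\mathbb E\,1_{\mathcal B}\Big[\int_{\theta\ge t}(\nu(Q)-\theta)^2+\int_{\theta<t}\nu^{[2]}\Big]\ll b\,\big(L(t)+\kappa W/t\big).$$
Consequently, for $\eta\ge t$, the quantity $\mathbb E[1_{\mathcal B}\,m\{|\nu(Q)-\theta|>\eta\}]$ obeys the same bound multiplied by $\eta^{-2}$.

*Proof.* First suppose that $\mathcal B$ is certain and $\mathbb E\nu=\mu$. By (2), $\int(\mathbb E\nu^{[2]}-\mu^{[2]})=0$. By (4), the integrand is at least $\mathbb E(\nu(Q)-\theta)^2-8\kappa\theta(1-\theta)$. Using this where $\theta\ge t$ gives the claim.

In general, $\mu$ equals $\mathbb E[1_{\mathcal B}\nu]/(2b)$ plus a multiple of a probability measure bounded by $2\mu$. Apply the first case to this mixture. ∎

## 5. Few angles are impossible

**Proposition 6.** There is no extremal sequence in which $u$ takes only $n^{o(1)}$ values.

*Proof.* Suppose there is one. By Lemma 4(a), $|Q|\le\theta n^{1+o(1)}$ and $1-\theta\le n^{o(1)}\log(n/|Q|)$. So (5) and (6) give
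$$L(n^{-1/10})\ll H,\qquad W\le n^{o(1)}H.$$
For spread measures and $t=n^{-1/10}$, the bound in Lemma 5 is therefore $O(bH)$. We shall deduce that $H=o(H)$.

*Step 1. Every ratio of differences of points of $P$ has height at most $n^{o(1)}H$.*

By (3) and the definition of $W$, there are $p\ne p'$ for which $\tilde h(z)=h((z-p)/(p'-p))$ satisfies $\sum_{z\in P}\tilde h(z)\le n^{1+o(1)}W$.

By Lemma 4(a),(b), each $p_0\in P$ occurs as $x$ or as $y$ in $n^{1-o(1)}$ triples with a common angle $u\ne1$. The other two points of these triples are related by one affine map. It fixes $p_0$ and has multiplier $u$ or $1-u$.

For two of the triples, these other points have $\tilde h\le n^{o(1)}W$. The fixed point is a rational function of bounded degree in those four points. Hence $\tilde h(p_0)\le n^{o(1)}W$, which proves the claim.

*Step 2. Let $\nu,\nu'$ be random measures on $P$. Suppose that on an event $\mathcal B$ they are spread, and $\nu'$ is the image of $\nu$ under an affine map with multiplier $z$. If $\mathbb E[1_{\mathcal B}\nu]$ and $\mathbb E[1_{\mathcal B}\nu']$ are at most $b\mu$, then*
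$$\mathbb E[1_{\mathcal B}\,h(z)]\ll bH.\tag{7}$$

Let $\mathcal M$ be the set of cells with $0.6\le\theta\le0.9$. If $\Pr(x\in Q)\le0.95$, then
$$\Pr(x\notin Q,\ y,y'\in Q,\ y\ne y')\ge0.004-\Pr\big(\Pr(y\in Q\mid x)<0.55\big).$$
By (3), the left side has integral $O(H)$. Applying Lemma 5 to the law of $x$, and to the law of $y$ given $x$, we get $m(\mathcal M)\ll H$.

Let $r_v(\nu)$ be the least radius of a ball of $\nu$-mass at least $3/4$. Let $r_v^-$ and $r_v^+$ be the least radii of balls of $\mu$-mass at least $0.6$ and more than $0.9$, respectively.

Consider the balls containing one of these three optimal balls. Radii between $r_v^-$ and $r_v^+$ give cells in $\mathcal M$. If $r_v(\nu)$ lies outside $[r_v^-,r_v^+]$, radii between it and this interval give cells with $|\nu(Q)-\theta|>0.1$. Therefore
$$\sum_v|\log(r_v(\nu)/r_v^-)|\le m(\mathcal M)+m\{|\nu(Q)-\theta|>0.1\}+O(1).$$
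The same holds for $\nu'$, and $r_v(\nu')=|z|_v\,r_v(\nu)$. Lemma 5 and $\Pr(\mathcal B)\le b$ now give (7).

*Step 3. Cross-ratios have small height.*

Draw $y_1,y_2,y_3$ independently from $\nu_C$, and let $\mathcal D$ be the event that they are distinct. Let $(p_1,\dots,p_4)$ be any fixed ordering of $(x,y_1,y_2,y_3)$, and put
$$\zeta=\frac{(p_2-p_3)(p_1-p_4)}{(p_1-p_3)(p_2-p_4)}.$$
We claim that $\mathbb E[1_{\mathcal D}h(\zeta)]=o(H)$.

Fix $j$ and put $\varepsilon=1/(100j)$. Up to affine maps of $\mathbb C$, the quadruple has $n^{o(1)}$ possible shapes. By Step 1, the shapes of probability less than $n^{-\varepsilon}$ contribute $o(H)$.

Condition on any other shape in $\mathcal D$. Form a chain of $2j$ quadruples by resampling repeatedly, alternately keeping $p_2$ and keeping $p_1$. Every quadruple in the chain has the same law.

Reveal $p_3$ in the odd-numbered quadruples and $p_4$ in the even-numbered ones. Given these data, the first $p_1$ determines the chain. The last $p_1$ is its image under an affine map with multiplier $\zeta^j$.

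Let $\mathcal G$ be the event that each of the $2j-1$ kept points has probability at least $n^{-1-\varepsilon}$, given the shape. It has probability $1-o(1)$. Each chain in $\mathcal G$ has probability at most
$$(n^{-2+\varepsilon+o(1)})^{2j}(n^{1+\varepsilon})^{2j-1}\le n^{-2j-0.9}.$$
Discard the data for which $\Pr(\text{data},\mathcal G)<n^{-2j-1/4}$. This costs probability at most $n^{-1/4}$.

Given $\mathcal G$ and any remaining data, the laws of the first and last $p_1$ are spread. Apply (7) with $b=2$ and $z=\zeta^j$, regarding the shape as part of the randomness. We get $\mathbb E[1_{\mathcal D}h(\zeta)]\ll H/j+o(H)$. Since $j$ is arbitrary, the claim follows.

*Step 4. Conclusion.*

Take the ordering $(x,y_1,y_2,y_3)$. Since the $y_i$ are equidistant from $x$, a direct calculation gives
$$\zeta/\bar\zeta=(y_3-x)/(y_2-x)=:u'.$$
The variable $u'$ has the law of $u$, and Step 3 gives $\mathbb E[1_{\mathcal D}h(u')]=o(H)$.

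By Lemma 4(b), with probability $1-o(1)$ the event $\mathcal D$ holds and $u'^3\ne1$. The number $1-\zeta$ is the cross-ratio in another ordering. So (Z) and Step 3 give $1=o(H)$.

It remains to treat repeated points. If $y_2=y_3$, then $h(u')=0$. On the event $y_1=y_2\ne y_3$, reveal $y_3$ and $u'$. Then $y_2$ is an affine function of $x$ with multiplier $1-1/u'$.

There are $n^{1+o(1)}$ possible data. Those of probability below $n^{-5/4}$ contribute $o(H)$, by Step 1. For the others, the conditional laws of $x$ and $y_2$ are spread. By Lemma 4(b), inequality (7) applies with $b=o(1)$, so this event contributes $o(H)$. The event $y_1=y_3\ne y_2$ is symmetric.

Thus $H=1+\mathbb E\,h(u')=o(H)$, a contradiction. ∎

## 6. Very small cells are negligible

**In §§6–9 we assume that $B=1/\gamma$.**

At each place choose a smallest ball of $\mu$-mass more than $1/2$. Call its centre $o_v$ and its radius $R_v$. Put
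$$a_v(p,p')=\log\frac{R_v}{|p-p'|_v},\qquad\pi_v(p)=\log^+\frac{|p-o_v|_v}{R_v}+\chi_v,\qquad S(p)=m\{\theta>1/2,\ p\notin Q\}.$$
The negative and positive parts of $a_v$ satisfy
$$a_v^-(p,p')\le\max(\pi_v(p),\pi_v(p')),\qquad a_v^+(p,p')\le m_v\{\theta\le1/2,\ Q\ni p,p'\}+O(\chi_v).\tag{8}$$
Also $\sum_v\pi_v(p)\le S(p)+O(1)$ and $\mathbb E_\mu S\ll W$.

By the product formula, $\sum_va_v(p,p')=\sum_v\log R_v$ for all $p\ne p'$. Averaging (8) over pairs shows that this constant is $O(W)$. Hence
$$\Big|\sum_v\log R_v\Big|\ll W,\qquad\sum_v|a_v(p,p')|\ll W+S(p)+S(p').\tag{9}$$
In particular $H\ll W$.

The next lemma says that cells rarely split a class very unevenly.

**Lemma 7.** Let $\hat q=\min(q,1-q)$. For fixed $0<\varepsilon<1/4$,
$$\int\mathbb E\,[1_{x\in Q}\,\hat q\,1_{\hat q<\varepsilon}]\ll\sqrt\varepsilon\,W.$$

*Proof.* For each class, let $a_v^*$ be the largest $s$ with $\nu_C\{a_v(x,\cdot)\ge s\}\ge\varepsilon$. Put $\tau_v=(a_v(x,y)-a_v^*)^+$. Given the class, $\tau_v>0$ has probability less than $\varepsilon$.

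Let $r=R_v\exp(-a_v^*)$. A cell with $q<\varepsilon$ does not contain the ball of radius $r$ about $x$. The cells containing $x,y$ with radius below $2^{-\chi_v}r$ have measure at most $\tau_v$. The larger cells containing $x$ with $q<\varepsilon$ have measure $O(\chi_v)$. So the part $q<\varepsilon$ of the integral is at most $\mathbb E\sum_v\tau_v+O(\varepsilon)$.

Since $a_v+a_{\bar v}$ is constant on the class, $\tau_{\bar v}=\log^+(|x-y|_v/r')$ for some $r'$ with $\nu_C\{|x-\cdot|_v\ge r'\}\ge\varepsilon$. A cell containing $x$ with $q>1-\varepsilon$ has radius at least $2^{-\chi_v}r'$. The cells of such radius that contain $x$ but not $y$ have measure at most $\tau_{\bar v}+O(\chi_v)$. When $\tau_{\bar v}=0$ they lie in a family of measure $O(\chi_v)$ that does not depend on $y$. So the part $q>1-\varepsilon$ obeys the same bound.

It remains to bound $\mathbb E\sum_v\tau_v$. Let $\bar a_v$ be the $\nu_C$-mean of $|a_v(x,\cdot)|$. Markov's inequality gives both $\tau_v\le a_v^+(x,y)+2\bar a_v$ and $\tau_v\le a_{\bar v}^-(x,y)+2\bar a_{\bar v}$. By (8) and (9),
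$$\mathbb E\sum_v\tau_v\le O(\varepsilon W)+\sum_v\int_0^\infty\Pr(\mathcal E_{v,s})\,ds,$$
where
$$\mathcal E_{v,s}=\{\tau_v>0,\ a_v(x,y)>s,\ \pi_{\bar v}(y)>s\}.$$

Put $j=\lfloor1/\varepsilon\rfloor$ and $\eta=\sqrt\varepsilon$. Take $y_1,\dots,y_j$ as in Lemma 4(d). Let $\nu$ be the law of $x$ given these points, and let $x'$ be a fresh sample from $\nu$.

Let $\mathcal E_l$ be the event $\mathcal E_{v,s}$ for the pair $(x,y_l)$. Let $\mathcal F_l$ be the part of $\mathcal E_l$ on which $\nu$ is spread and $\nu\{a_v(\cdot,y_l)>s\}\ge\eta$. Then
$$\Pr(\mathcal E_l\setminus\mathcal F_l)\le2\eta\Pr(\pi_{\bar v}(y)>s),\qquad\Pr(\mathcal E_l\cap\mathcal E_{l'})\le\varepsilon\Pr(\mathcal E_l)\quad(l\ne l').$$
On $\bigcup_l\mathcal F_l$, with conditional probability at least $\eta/2$, we have $x'\ne x$ and $a_v(x,x')>s-\chi_v$. Bonferroni's inequality therefore gives
$$\Pr(\mathcal E_{v,s})\le4\eta\Pr(\pi_{\bar v}(y)>s)+\frac4{j\eta}\Pr\big(x'\ne x,\ a_v(x,x')>s-\chi_v\big).$$
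Integrate over $s$, sum over $v$, and use (9). ∎

**Lemma 8.** Put $t_0=n^{-\sqrt\gamma}$.

(a) $L(t_0)=o(W)$. So for spread measures, $t=t_0$ and fixed $b$, the bound in Lemma 5 is $o(W)$.

(b) For fixed $0<t\le1/2$,
$$\int_{\theta\ge t}|\Pr(x,y\in Q)-\theta^2|=o(W),\qquad\int_{\theta<t}\Pr(x,y\in Q)=L(t)+o(W).$$

(c) There is an absolute constant $K_0$ such that $\mathbb E_\mu[S\,1_{S>K_0W}]=o(W)$.

*Proof.* (a) If $q\ge\varepsilon$, then $1-q^\gamma\le\gamma(1-q)/\varepsilon$. By Lemma 7 and (6), $J\ll(\sqrt\varepsilon+\gamma/\varepsilon)W$, so $J=o(W)$. If $\theta<t_0$, then $|Q|\le n^{1-\sqrt\gamma/2}$, and so $(\log|Q|/\log n)^B=o(1)$. Now apply (5).

(b) Let $(p,p')$ be $(x,y)$ in random order, and let $\nu_p$ be the law of $p'$ given $p$. Then
$$\Pr(x,y\in Q)-\theta^2=\mathbb E[(1_{p\in Q}-\theta)(\nu_p(Q)-\theta)].$$
Cauchy–Schwarz and (a) give the first claim. The second then follows from (2) and (4).

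(c) Fix $\delta>0$, and let $\nu$ be $\mu$ conditioned on any set of mass at least $\delta$. By (a), $\int_{\theta\le1/2}\nu^{[2]}\ll W$, with an absolute constant. By (4) and (2),
$$\mathbb E_\nu S\ll\int_{\theta>1/2}(1-\nu^{[2]})\le\int_{\theta>1/2}(1-\mu^{[2]})+\int_{\theta\le1/2}\nu^{[2]}\ll W.$$
So $\mathbb E_\nu S\le K_0W$. It follows that $\{S>K_0W\}$ has mass less than $\delta$. Enlarging it to a set of mass between $\delta$ and $2\delta$ gives $\mathbb E_\mu[S1_{S>K_0W}]\le2\delta K_0W$. ∎

## 7. Moderately small cells are not negligible

**Lemma 9.** After passing to a subsequence, there is $c_0>0$ such that $\liminf L(t)/W\ge c_0$ for every fixed $t>0$.

*Proof.* Pass to a subsequence on which $L(t)/W$ converges for every rational $t\le1/2$. Suppose the limits tend to $0$ with $t$. Write $\delta(t)$ for any quantity that tends to $0$ with $t$.

For fixed small $t$, call a cell *light* if $\theta<t$, *heavy* if $\theta>1-t$, and *middle* otherwise. The middle cells have measure $O(W/t^2)$.

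By Lemma 4(b), there is an event $\mathcal R$ of probability $1-o(1)$, depending only on the class, on which the atoms of $\nu_C$ are $o(1)$. Lemma 5, applied with arbitrarily small fixed thresholds, gives
$$\mathbb E\,1_{\mathcal R}\int_{\theta\ge t}(q-\theta)^2=o(W),\qquad\mathbb E\,1_{\mathcal R}\int_{\rm light}\nu_C^{[2]}\le\delta(t)W.\tag{10}$$

*Step 1. Heavy cells are negligible.*

On a heavy cell, either $1-q<2t$ or $|q-\theta|>t$. Use Lemma 7 in the first case, (10) in the second, and Lemma 8(c) outside $\mathcal R$. This gives $\int_{\rm heavy}\Pr(x\in Q,\ y\notin Q)\le\delta(t)W$.

By Lemma 8(b),
$$\int_{\rm heavy}\Pr(x,y\notin Q)=\int_{\rm heavy}(1-\theta)^2+o(W)\ll tW.$$
So the law $\beta$ of $y$ satisfies $\int_{\rm heavy}(1-\beta(Q))\le\delta(t)W$. By (2), (4) and Lemma 8(a),
$$\int_{\rm heavy}(1-\theta)\ll\int_{\rm heavy}(1-\mu^{[2]})=\int_{\rm heavy}(1-\beta^{[2]})+\int_{\theta\le1-t}(\mu^{[2]}-\beta^{[2]})\le\delta(t)W.\tag{11}$$

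*Step 2. The function $\log|x-y|_v$ is almost a function of $x$ plus a function of $y$.*

For distinct $y,p\in C$ we have $\overline{(y-p)}\,(y-x)=-(y-p)\,\overline{(p-x)}$. Hence
$$\log|x-y|_v=\log|y-p|_v-\log|y-p|_{\bar v}+\log|x-p|_{\bar v}.$$
On $\mathcal R$, average this over $p\sim\nu_C$ conditioned on $p\ne y$. Express the three terms on the right by (1), and make three replacements:

- drop the light cells;
- count every heavy cell as containing both points;
- in each middle cell, replace $\Pr(p\in Q)$ by $\theta$.

By Lemma 8(b), (10) and (11), the expected total absolute error is at most $\delta(t)W$. Each resulting term depends only on $x$ or only on $y$. So there are functions $\phi_v,\psi_v$ with
$$\mathbb E\,1_{\mathcal R}\sum_v\big|\log|x-y|_v-\phi_v(x)-\psi_v(y)\big|\le\delta(t)W.$$

Now draw $x_1$ from the law of $x$. Draw $y_1,y_2$ independently from the law of $y$ given $x=x_1$. Draw $x_2$ from the law of $x_1$ given $y_1,y_2$. Each pair $(x_i,y_j)$ has the law of $(x,y)$.

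Let $\mathcal G$ be the event that the four points are distinct, the four pairs satisfy $\mathcal R$, and the four successive conditional laws are spread. By Lemma 4, it has probability $1-o(1)$. In the cross-ratio
$$\zeta=\frac{(x_1-y_2)(x_2-y_1)}{(x_1-y_1)(x_2-y_2)}$$
the functions $\phi_v,\psi_v$ cancel. Since $t$ is arbitrary,
$$\mathbb E[1_{\mathcal G}h(\zeta)]=o(W).\tag{12}$$

*Step 3. The same cross-ratio has large height.*

By (11), we may fix $t$ so that $W\ll1+m(\text{middle})$. In this step constants may depend on $t$.

Let $Q^*=Q$ at finite places. At archimedean places let $Q^*$ be the concentric disc with $20$ times the radius. For a small constant $t'\le t$, let $\mathcal M$ consist of the cells with $\mu(Q)\ge t'$ and $\mu(Q^*)\le1-t'$.

We claim that $m(\mathcal M)\gg W$. At finite places $\mathcal M$ contains the middle cells. At an archimedean place, let $r_-$ and $r_+$ be the least radii of discs of mass at least $t$ and more than $1-t$, respectively. The middle cells have measure $O(1+\log(r_+/r_-))$.

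For $r_-/40\le r<r_+/20$, a covering argument gives a disc of radius $r/2$ and mass at least $t'$. Every disc of radius $r$ containing it lies in $\mathcal M$. So $m_v(\mathcal M)\gg1+\log(r_+/r_-)$, and the claim follows.

For $Q\in\mathcal M$, draw the four points in order. Let $\mathcal D_Q$ be the event that one of the four conditional laws differs from $\mu$ by more than $t'/2$ on $Q$ or on $Q^*$. Then
$$\Pr(\mathcal G,\ x_1,y_1\in Q,\ x_2,y_2\notin Q^*)\ge(t'/2)^4-o(1)-\Pr(\mathcal G\cap\mathcal D_Q).$$
By Lemma 8(a), the last term has integral $o(W)$. So the left side has integral $\gg W$.

On the other hand, for fixed points, the cells at $v$ with $x_1,y_1\in Q$ and $x_2,y_2\notin Q^*$ have measure at most $\log^+|\zeta|_v$. To see this, suppose such a cell exists, and put $d=|x_1-y_1|_v$ and $d'=\min(|x_1-y_2|_v,|x_2-y_1|_v)$. At a finite place, the radii lie in $[d,d']$ and $|\zeta|_v\ge d'/d$. At an archimedean place, they lie in $[d/2,d'/19]$ and $|\zeta|_v\ge d'/(3d)$.

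Hence $\mathbb E[1_{\mathcal G}h(\zeta)]\gg W$, contradicting (12). ∎

## 8. Common divisors force an algebraic relation

**Lemma 10.** There are a fixed $\eta>0$, an integer $D=n^{o(1)}$, and a set $\mathcal T$ of triples $(x,y,y')$ of distinct points with $\Pr(\mathcal T)\ge\eta$, such that the following holds. For each $p_0\in P$ there is a nonzero polynomial $F_{p_0}$, of degree less than $D$ in each of two variables, with $F_{p_0}(p_1,p_2)=0$ whenever $(p_0,p_1,p_2)$ is a permutation of a triple in $\mathcal T$.

*Proof. Step 1. Interpolation nodes.*

Let $D=\lceil t_0^{-2}\rceil$, so that $D\to\infty$ and $D=n^{o(1)}$. Sample $\xi_1,\dots,\xi_D$ independently from $\mu$. Put
$$e_v(p)=\pi_v(p)+\frac1D\sum_i\pi_v(\xi_i)+\frac1D\sum_{i:\,\xi_i\ne p}a_v^+(p,\xi_i),\qquad\Lambda(p)=\sum_v\max_{i:\,\xi_i\ne p}a_v^+(p,\xi_i).$$
For $p\sim\mu$, inequality (9) gives $\mathbb E\sum_ve_v(p)\ll W$. By (8) and Lemma 8(a),
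$$\mathbb E\Lambda(p)\ll1+\int_{t_0\le\theta\le1/2}\theta+D\,L(t_0)=o(DW).$$
The nodes are distinct with probability $1-o(1)$. Fix distinct nodes for which both bounds hold on average over $p$.

*Step 2. A large common divisor.*

For fixed $A\ge1$ define
$$G(p_0,p_1,p_2)=\sum_v\Big(\min_{i<j}a_v(p_i,p_j)-A\sum_ie_v(p_i)\Big)^+.$$
We claim that $\mathbb E\,G(x,y,y')\gg c_0^2W$, with a constant independent of $A$.

Put $A'=12A+6$, $b_v(p)=e_v(p)+e_{\bar v}(p)$ and $b_v=\max(b_v(x),b_v(y))$. By Lemmas 8(b) and 9, for every fixed $t$,
$$\int_{\theta<t}\Pr(x,y\in Q)\ge(c_0-o(1))W.$$

Let $p$ be either $x$ or $y$. The cells containing $p$ with $\theta\le1/2$ and radius at least $R_v\exp(-A'b_v(p))$ have $m_v$-measure $O(A'b_v(p))$. If such a cell has $\theta<t$, it contains the other point with conditional probability at most $2t$, unless that conditional law differs from $\mu$ by more than $t$ on it. By Lemma 8(a), these cells contribute $O(A'tW)+o(W)$ to the integral above. Choose $t$ so that this is below $c_0W/4$.

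The remaining cells containing $x,y$ have measure at most $(a_v(x,y)+\chi_v-A'b_v)^+$. The quantity
$$\sigma_v=a_v(x,y)+a_{\bar v}(x,y)$$
depends only on the class, and (8) gives $a_v(x,y)+\chi_v\le\sigma_v+2b_v$. Hence
$$\mathbb E\sum_v\sigma_v1_{\sigma_v>(A'-2)b_v}\ge c_0W/2.$$

Call $y$ *good at $v$* if $\sigma_v>(A'-2)b_v$ and $a_v(x,y)\ge\sigma_v/2$. By the symmetry $v\leftrightarrow\bar v$, we have $\mathbb E\sum_v\sigma_v1_{y\text{ good}}\ge c_0W/4$. By (9), $\mathbb E\sum_v\sigma_v^+\ll W$. Since $y,y'$ are independent given the class, Cauchy–Schwarz gives
$$\mathbb E\sum_v\sigma_v1_{y,y'\text{ good}}\gg c_0^2W.$$
When both are good, the summand of $G$ at $v$ is at least $\sigma_v/2-(3A+1)\sigma_v/(A'-2)=\sigma_v/4$. This proves the claim.

By (9), $G\ll W+S(x)+S(y)$. Lemma 8(c) therefore gives $\Pr(G\ge\eta W)\ge2\eta$, for some $\eta>0$ depending only on $c_0$.

By Markov's inequality there is a set $\mathcal T$ of probability at least $\eta$ on which $G\ge\eta W$, the three points are distinct and are not nodes, and each point $p$ satisfies
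$$\sum_ve_v(p)\le K_1W,\qquad\Lambda(p)=o(DW).$$
Here $K_1\ge1$ depends only on $c_0$. We may therefore choose a small $\kappa>0$ in terms of $\eta$ and $K_1$, and then put $A=3/\kappa$ and $N=\lfloor\kappa D\rfloor$.

*Step 3. The determinant.*

Fix $p_0$ occurring in $\mathcal T$. Let $\ell_i(z)=\prod_{j\ne i}(z-\xi_j)$, and write $\ell_i(p_0+s)=\sum_kc_{ik}s^k$. The products $\ell_i(z)\ell_j(z')$ form a basis of the polynomials of degree less than $D$ in each variable. Consider two kinds of row vectors indexed by $(i,j)$:

- the $N^2$ *Taylor rows* $(c_{ik}c_{jk'})$, for $0\le k,k'<N$, which are linearly independent;
- the *evaluation rows* $(\ell_i(p_1)\ell_j(p_2))$, for the pairs $(p_1,p_2)$ in the statement.

If $F_{p_0}$ does not exist, the evaluation rows span. Then $D^2-N^2$ of them complete the Taylor rows to a matrix with nonzero determinant. We bound this determinant at each place, using sup norms of rows.

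Expanding the product $\ell_i$ gives
$$|c_{ik}|_vR_v^k\le M_v:=R_v^{D-1}\exp(De_v(p_0)).$$
At archimedean places the same bound holds for the sum over $k$. By (9), each Taylor row therefore has $\sum_v\log\|\text{row}\|_v\le O(K_1DW)$.

An evaluation row has norm $E_v(p_1)E_v(p_2)$, where $E_v(p)=\max_i|\ell_i(p)|_v$. The definition of $e_v$ gives
$$E_v(p)\ge R_v^{D-1}\exp(-De_v(p)).$$
The product formula for $\prod_i(p-\xi_i)$ gives
$$\sum_v\log E_v(p)\le\Lambda(p)+O(W)=o(DW).$$

Suppose that $a:=\min_{i<j}a_v(p_i,p_j)>0$ at the place $v$. Subtract Taylor rows from the evaluation row so as to remove all terms with $k,k'<N$ from its expansion at $(p_0,p_0)$. This does not change the determinant. The new row has norm at most
$$M_v^2\exp(-Na)\le E_v(p_1)E_v(p_2)\exp\Big(2D\sum_ie_v(p_i)-Na\Big).$$

At each place use the better of the old and new rows. Since $AN\ge2D$, each evaluation row contributes at most $o(DW)-NG\le o(DW)-N\eta W$ in total. The product formula now gives
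$$0=\sum_v\log|\det|_v\le\log (D^2)!+O(K_1N^2DW)+(D^2-N^2)\big(o(DW)-N\eta W\big).$$
Dividing by $D^3W$ yields $0\le O(K_1\kappa^2)-(1-\kappa^2)\kappa\eta+o(1)$. This is false for small $\kappa$. ∎

## 9. From an algebraic relation to few angles

Call a set of triples *negligible* if it has probability $o(1)$. By Lemma 4(a), the triples that meet a given set of $n^{o(1)}$ points are negligible. By Lemma 4(b), so is any set of triples in which $(x,y)$ leaves only $O(1)$ choices for $y'$.

**Lemma 11.** Let $\Gamma$ be a curve of degree $n^{o(1)}$, each of whose irreducible components has infinitely many real points. Then the triples with $x,y,y'\in\Gamma$ are negligible.

*Proof.* Discard triples with $y=y'$. Discard also those containing a point that lies on two components or is the centre of a circular component. Let $V\ni y$ and $V'\ni y'$ be the components. We discard two further sets.

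1. Triples in which $V=V'$ has degree at most $4$. Here $(x,y)$ leaves at most $8$ choices for $y'$.
2. Remaining triples in which the bisector of $yy'$ is a component of $\Gamma$, or reflects $V$ onto $V'$. By (S) there are $n^{o(1)}$ such lines. Apart from $n^{o(1)}$ points, each $x$ lies on at most one of them, and then $(x,y)$ determines $y'$.

By Bézout's theorem, each remaining bisector meets $\Gamma$ in $n^{o(1)}$ points and bisects $n^{o(1)}$ pairs in $V\times V'$.

Suppose that, along a subsequence, the remaining triples have probability bounded below. Apply Lemma 4(a),(c) and the pigeonhole principle. We obtain components $V,V',\Gamma_1,\dots,\Gamma_{60}$ and $n^{2-o(1)}$ pairs $(y,y')\in V\times V'$, each having distinct apexes $x_i\in\Gamma_i$ for $1\le i\le60$.

These pairs have $n^{2-o(1)}$ distinct bisectors. By Lemma 3, any three of the $\Gamma_i$ have a union of degree at most $3$. So each occurs at most three times in the list. There are then at least $20$ different ones, and all of them must be lines.

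Take one of these lines as the horizontal axis, and put $\psi(y)=(\operatorname{Re}y,|y|^2)$. If a real point $s$ is equidistant from $y$ and $y'$, then $\psi(y)$ and $\psi(y')$ lie on a line of slope $2s$.

We thus get $n^{2-o(1)}$ collinear triples on the Zariski closures of $\psi(V)$ and $\psi(V')$ and the line at infinity. They are proper, because the axis is not the bisector and $s$ is not the centre of a circular component. By Lemma 3, applied after a projective transformation, the two closures have a union of degree at most $2$.

In particular $V$ and $V'$ have degree at most $4$, so $V\ne V'$. If the two closures coincide, the axis reflects $V$ onto $V'$. By (S), this happens for at most $16$ axes. Otherwise both closures are lines, and each of $V,V'$ is a circle centred on the axis or a line perpendicular to it.

The last alternative holds for at least two axes. There are two cases.

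- *The axes cross.* Then $V,V'$ are circles centred at the crossing point, which we take as the origin. Let $\phi_1,\phi_2$ be the projections onto the axes.
- *The axes are parallel.* Then $V,V'$ are lines perpendicular to them. Let $\phi_1,\phi_2$ be the squared distances to the axes.

In both cases, the apex on the $i$th axis determines $\phi_i(y)-\phi_i(y')$. So this difference takes at most $n$ values on our pairs. Each $\phi_i$ is at most two-to-one on $V$ and on $V'$. The map $(\phi_1,\phi_2)$ sends $V$ bijectively to an ellipse or a parabola.

There are $n^{1-o(1)}$ points $y$ that each lie in $n^{1-o(1)}$ of our pairs. If $T$ is any set of $n^{1-o(1)}$ such points, Cauchy–Schwarz shows that $\phi_i(T)$ has additive energy $n^{3-o(1)}$.

Apply the first part of (A) twice. We obtain a set $T$ of size $n^{1-o(1)}$ for which both $\phi_1(T)$ and $\phi_2(T)$ have sumsets of size at most $n^{1+o(1)}$. Restricting to one convex or concave arc contradicts the second part of (A). ∎

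**Proposition 12.** There is a set $U$ of size $n^{o(1)}$ with $\Pr(u\in U)\ge\eta/2$.

*Proof.* Consider a triple in $\mathcal T$. Let $(p_0,p_1)$ be one of $(x,y)$, $(x,y')$, $(y,x)$, $(y',x)$, and let $p_2$ be the third point. With $s=p_1-p_0$, the difference $p_2-p_0$ equals $u^{\pm1}s$ or $(1-u^{\pm1})s$. So Lemma 10 gives a nonzero polynomial relation $G(s,u)=0$ of degree $O(D)$, depending only on $p_0$ and the case.

Write $G=G_0(u)G_1(s,u)$, where $G_1$ has no factor depending on $u$ alone. Suppose that $G_1(s,u)=0$. Since $|u|=1$, we also have $\overline{G_1}(\bar s,1/u)=0$.

Regard $s$ and $\bar s$ as independent variables and clear denominators. The two polynomials are then coprime, so eliminating $u$ gives a nonzero relation between $s$ and $\bar s$ of degree $O(D^2)$.

Hence each $p\in P$ has a set $U_p$ of size $O(D)$ and a real curve $\Gamma_p$ of degree $O(D^2)$ such that, in all four cases,
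$$u\in U_{p_0}\quad\text{or}\quad p_1\in\Gamma_{p_0}.\tag{13}$$

Choose $\omega=n^{o(1)}$ that tends to infinity and exceeds every $|U_p|$, every $\deg\Gamma_p$, and $n^2\max\Pr(x,y)$. Then any $O(n^2/\omega^2)$ triples, or pairs $(x,y)$, are negligible.

Let $\Gamma$ be the union of the irreducible curves of degree at most $\omega$ that contain at least $n/\omega^{60}$ points of $P$. By Bézout's theorem there are at most $2\omega^{60}$ of these. Each has a nonsingular real point, so Lemma 11 applies to $\Gamma$. Apart from negligible triples, we may replace $\Gamma_{p_0}$ by $\Gamma$ in (13).

By Lemma 11, we may assume that $x,y,y'$ do not all lie on $\Gamma$. Then (13) leaves two cases.

*Case 1: $u\in U_y\cap U_{y'}$.* Let $r(u)=\#\{p:u\in U_p\}$, so that $\sum_ur(u)\le\omega n$. The data $(y,y',u)$ determine $x$. So the angles with $r(u)<n/\omega^3$ account for at most $\sum r(u)^2\le n^2/\omega^2$ triples. There are at most $\omega^4$ other angles, and we put them in $U$.

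*Case 2: $u\in U_x$.* The triple comes from one of at most $\omega n$ rotations $z\mapsto x+u(z-x)$ with $u\ne1$. Those that send fewer than $n/\omega^3$ points of $P$ into $P$ give negligible triples.

Apply (E) repeatedly to the other rotations. All but $n/\omega^2$ of them fall into at most $\omega^{50}$ groups, and the leftover ones give negligible triples. In each group, either the multiplier is constant or all the rotations send some point $o$ to the same point $o'$. Put the constant multipliers in $U$.

Consider a group of the second kind. If $o=o'$, then $x=o$, and these triples are negligible. So are those with $y=o$. Otherwise $x$ lies on the bisector of $oo'$, we have $|y-o|=|y'-o'|$, and $(y,y')$ determines the triple.

Apart from $O(n^2/\omega^{60})$ triples, this bisector, the circle about $o$ through $y$, and the circle about $o'$ through $y'$ each contain at least $n/\omega^{60}$ points of $P$. Then $x,y,y'\in\Gamma$. So the groups of the second kind are negligible in total.

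Thus $u\in U$ on all but a negligible part of $\mathcal T$. ∎

## 10. Proof of Theorem 1

Suppose the theorem is false. Then for every $i\ge4$ there is a set, of some size $N$, with
$$\sum_{x\ne y}k(x,y)^{1/i}>i\,N^2(\log_2N)^i.$$
The equalities and non-equalities between its squared distances are polynomial conditions over $\mathbb Q$. By transfer for real closed fields, we may take the points to be algebraic.

Put $\gamma=1/i$ and $B=i$. Split the set at random into $X$ and $Y$. As classes take the intersections of $Y$ with the circles centred at points of $X$. By convexity, for some split the weight $f=1$ has $\mathcal N\ge\frac18\sum k(x,y)^\gamma$.

Maximizing $\Phi/(\log_2n)^B$ over weights therefore gives an extremal sequence, with $\Phi\ge(i/8)(\log_2n)^B$. By Proposition 12, along a subsequence there are sets $U$ of size $n^{o(1)}$ with $\Pr(u\in U)\ge\eta_1$, for a fixed $\eta_1>0$.

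In each class, choose $y_C$ to maximize the $\nu_C$-mass of
$$C'=\{y'\in C:(y'-x)/(y_C-x)\in U\}.$$
Discard the classes of probability zero. The classes $(x,C')$ form a new system, all of whose angles lie in $U/U$. For the same weight, its value of $\Phi$ is $\Phi\cdot\mathbb E\,\nu_C(C')^{1+\gamma}\ge\eta_1^2\Phi$.

Now maximize over weights for the new system, with $B=1$. Call the resulting value and support size $\Phi'$ and $n'$. Then
$$\frac{\Phi'}{\log_2n'}\ge\frac{\eta_1^2\,\Phi}{\log_2n}\to\infty,$$
so this is again an extremal sequence.

The new classes are subsets of the old ones. Maximality of the first weight therefore gives $\Phi'/(\log_2n')^i\le\Phi/(\log_2n)^i$. Combining the two inequalities,
$$\Big(\frac{\log n'}{\log n}\Big)^{i-1}\ge\eta_1^2.$$
Hence $n'\ge n^{1-o(1)}$, and so $|U/U|=(n')^{o(1)}$. This contradicts Proposition 6. ∎
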